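\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\sq}{\sqrt{-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sK}{\mathcal K}
\newcommand{\sO}{\mathcal O}
\newcommand{\sR}{\mathcal R}
\newcommand{\sV}{\mathcal V}
\newcommand{\sW}{\mathcal W}

\begin{document}

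\title{Flops and Hermitian curvature flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On a Calabi-Yau manifold, the K\"ahler-Ricci flow and the flow by the first Ricci-Chern curvature never become singular. We prove that the flow by the second Ricci-Chern curvature can, and so can every Hermitian curvature flow. On any compact complex threefold, each $(-1,-1)$-curve is contracted in finite time by some solution, and this solution continues on the flopped threefold. The same happens for the anomaly flow of conformally balanced metrics.
\end{abstract}

\section{Introduction}

By a classical theorem of Cao (\cite{Cao}), the K\"ahler-Ricci flow on a compact K\"ahler manifold with $c_1=0$ exists for all time and converges to a Ricci-flat metric. More generally, it exists for all time whenever the canonical bundle is nef (\cite{TZ}). A Hermitian metric has several Ricci curvatures, and hence several candidates for a Ricci flow. For the first Ricci-Chern curvature, both statements remain true for \emph{arbitrary Hermitian} initial metrics, by Gill (\cite{Gill}) and Tosatti-Weinkove (\cite{TW}).

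Liu-Yang (\cite{LY}) showed that vanishing theorems are governed by the \emph{second} Ricci-Chern curvature $\Theta^{(2)}_{k\bar\ell}=h^{i\bar j}\Theta_{i\bar jk\bar\ell}$. They proposed the flow
\begin{equation}\label{second}
\frac{\p h}{\p t}=-\Theta^{(2)}+\mu h,\qquad \mu\in\R,
\end{equation}
proved short time existence, and left long time existence as a problem. For $\mu=0$ this is one of the \emph{Hermitian curvature flows} of Streets-Tian (\cite{ST1}),
\begin{equation}\label{HCF}
\frac{\p h}{\p t}=-\Theta^{(2)}+Q .
\end{equation}
Here $Q$ is a Hermitian tensor given by a fixed linear combination of double contractions of $T\otimes\bar T$, and $T$ is the torsion of the Chern connection. The family also contains the pluriclosed flow (\cite{ST2}) and the flow of Ustinovskiy (\cite{Us}). On K\"ahler metrics all members reduce to the K\"ahler-Ricci flow. K\"ahler-Einstein metrics with $c_1\le0$ are known to be dynamically stable (\cite{ST1}), and there are a priori estimates for (\ref{second}) in the presence of a background metric of nonpositive bisectional curvature (\cite{GV}). The basic question is whether Cao's theorem holds for general Hermitian initial metrics.

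We show that it fails for every flow (\ref{HCF}), and that the failure has a precise meaning in birational geometry. A \emph{$(-1,-1)$-curve} in a threefold $M$ is a smooth rational curve $\Gamma^-$ with normal bundle $\sO(-1)^{\oplus2}$. It contracts to a node of a complex space $M_0$. The other small resolution $M^+\supset\Gamma^+$ of this node is the \emph{flop} of $M$. We write $M^-=M$.

\begin{theorem}\label{A}
Let $M$ be a compact complex threefold with a $(-1,-1)$-curve $\Gamma^-$. For every $Q$, there are $\tau>0$ and smooth solutions $h(t)$ of (\ref{HCF}) on $M^-\times[-\tau,0)$ and on $M^+\times(0,\tau]$ with the following properties.
\begin{description}
\item[(1)] As $t\to0^\pm$, the area of $\Gamma^\pm$ is $(4\pi+o(1))|t|^3$, and the maximum of the Chern curvature is comparable to $|t|^{-3}$. In particular, $t=0$ is a singular time.
\item[(2)] The two solutions form one smooth solution on $(M\setminus\Gamma^-)\times[-\tau,\tau]$. At the node, $h(0)$ is asymptotic to the Ricci-flat K\"ahler cone metric. As $t\to0^\pm$, $(M^\pm,h(t))$ converges to $(M_0,h(0))$ in the Gromov-Hausdorff sense.
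\item[(3)] As $t\to0^\pm$, the metrics $|t|^{-3}h(t)$, based at $\Gamma^\pm$, converge smoothly to the Ricci-flat K\"ahler metric of Candelas-de la Ossa on the total space of $\sO(-1)^{\oplus 2}$.
\end{description}
\end{theorem}

\begin{corollary}\label{B}
In every dimension $n\ge3$, there is a projective manifold with trivial canonical bundle on which each of the flows (\ref{second}) and (\ref{HCF}) has a solution with a finite time singularity. For $n=3$ one can take a general quintic threefold. In this case (\ref{HCF}) can flow through the singularity onto a non-K\"ahler manifold.
\end{corollary}

Next we consider balanced manifolds, that is, manifolds with a Hermitian metric whose $(n-1)$-st power is closed. On a threefold with a nowhere vanishing holomorphic $3$-form $\Omega$, the \emph{anomaly flow} with zero slope, or Type IIB flow, is
\begin{equation}\label{anomaly}
\frac{\p}{\p t}\left(|\Omega|_\omega\,\omega^2\right)=2\sq\,\p\bp\omega,\qquad d\left(|\Omega|_\omega\,\omega^2\right)=0 .
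\end{equation}
Phong-Picard-Zhang (\cite{PPZ}) proved that it converges to a Ricci-flat K\"ahler metric if $|\Omega|_\omega\omega^2$ is initially the square of a K\"ahler form. Bedulli-Vezzoni (\cite{BV}) proved stability near such metrics. This flow preserves the cohomology class of $|\Omega|_\omega\omega^2$, but that does not prevent singularities.

\begin{theorem}\label{C}
Let $M$ be a compact balanced threefold with trivial canonical bundle and a $(-1,-1)$-curve. After multiplying $\Omega$ by a constant, there is a solution of (\ref{anomaly}) with properties (1), (2) and (3) of Theorem \ref{A}. In particular, the anomaly flow develops finite time singularities on a general quintic threefold.
\end{theorem}

The mechanism is the following. The Candelas-de la Ossa metrics form a family $\omega_v$, $v\in\R$, where $4\pi|v|$ is the area of the curve and the sign of $v$ selects the resolution. In K\"ahler geometry $v$ is a cohomology class, so it cannot move. In Hermitian geometry one may replace $v$ by a function $V$ of time and of the distance to the curve. To first order, every flow (\ref{HCF}) then becomes the radial heat equation in the \emph{plane} for $V$. A solution of the heat equation can change sign at the origin, and this sign change is the flop.

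The idea of driving a singularity by an eigenmode on a stationary cone, and of removing the unstable modes by a topological argument, goes back to Vel\'azquez (\cite{Ve}). It was used for the Ricci flow by Stolarski (\cite{St}), and a continuation past such a singularity of mean curvature flow is constructed in \cite{ADS}. Those works assume a large symmetry group. Here $M$ has no symmetry, and the cone lies exactly on the borderline of Hardy's inequality. We handle both points by a weighted estimate for $d+d^*$. In the K\"ahler setting, flips under the K\"ahler-Ricci flow are studied in \cite{SY}, and flops along paths of Ricci-flat metrics in \cite{RZ}.

\begin{remark}
To our knowledge, these are the first finite time singularities of any of these flows on K\"ahler manifolds with nef canonical bundle. The theorems say nothing about surfaces, about manifolds with ample canonical bundle, or about pluriclosed initial metrics for the pluriclosed flow. We do not claim that the singularities are stable.
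\end{remark}

\section{Various metrics near a $(-1,-1)$-curve}

We identify a metric $h$ with the form $\omega_h=\sq\,h_{i\bar j}dz^i\wedge d\bar z^j$. We put $D=d+d^*$ and $\Box=\frac12D^2$. The function $\chi$ is a fixed cutoff, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

\subsection{Ricci-flat metrics on the cone and its resolutions}

Let $Z=\{z\in\C^{2\times2}:\det z=0\}$ and $Z^*=Z\setminus\{0\}$. The image and the kernel of $z$ define a map $Z^*\to\PP^1\times\PP^1$. The closures of the graphs of its two components are the small resolutions $Y^+$ and $Y^-$. Both are isomorphic to the total space of $\sO(-1)^{\oplus2}$. Let $\alpha_1,\alpha_2$ be the pull-backs of the Fubini-Study forms of area $2\pi$, and set
\[
s=\log|z|^2,\qquad \rho=|z|^{4/3},\qquad \eta=\sq\,\p s\wedge\bp s,\qquad \varphi=\alpha_1-\alpha_2 .
\]
Then $\sq\,\p\bp s=\alpha_1+\alpha_2$ and $d\eta=-(\alpha_1+\alpha_2)\wedge ds$. A prime denotes $d/ds$. For any functions $f(s)$ and $R(s)$, the following $(2,2)$-form is closed:
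\begin{equation}\label{Xi}
\Xi(f,R)=f\,\alpha_1\wedge\alpha_2+\left(\tfrac12f'(\alpha_1+\alpha_2)+R\varphi\right)\wedge\eta .
\end{equation}

For $v\in\R$, define $c\ge|v|$ by $(c-|v|)^2(c+2|v|)=\rho^3$. Then $(c^2-v^2)c'=\frac23\rho^3$. Put
\[
\omega_v=(c+v)\alpha_1+(c-v)\alpha_2+c'\eta,\qquad
\Phi_v=\frac{(c+v)^2\alpha_1-(c-v)^2\alpha_2}{c^2}.
\]
Let $Y_v$ be $Y^+$, $Z^*$ or $Y^-$ according as $v>0$, $v=0$ or $v<0$. The forms $\omega_v$ are the metrics of \cite{CO}, and $\omega_0$ is a cone metric with radius $r=\sqrt{3\rho}$. The dilation which multiplies $\rho$ by $\tau$ pulls $\omega_{\tau v}$ back to $\tau\omega_v$. Hence $\omega_v$ has uniformly bounded geometry at the scale $\sqrt\sigma$, where
\[
\sigma=\rho+|v|
\]
is comparable to $c$. We write $O_*(f)$ for a tensor whose $j$-th spatial covariant derivative is bounded by $C_jf\sigma^{-j/2}$ for all $j\ge0$.

\begin{lemma}\label{model}
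\begin{description}
\item[(1)] $\omega_v$ is a Ricci-flat K\"ahler metric on $Y_v$, and its volume form does not depend on $v$. For $v\ne0$ the zero section has area $4\pi|v|$. Moreover
\[
\Box c=-2,\qquad |\p c|^2\le\tfrac23c,\qquad |\nabla\rho|^2\le C\sigma .
\]
\item[(2)] For $v\neq0$, the forms $\Phi_v$ and $\p_v\omega_v$ are smooth on $Y_v$ and are $O_*(\sigma^{-1})$. On $\{\rho\ge|v|\}$, both are equal to $\varphi+O_*(|v|\rho^{-2})$, while $\omega_v=\omega_0+O_*(|v|\rho^{-1})$ and $c=\rho+O_*(v^2\rho^{-1})$.
\item[(3)] The form $f(c)\Phi_v$ is coclosed for every smooth function $f$.
\item[(4)] On the cone, $\Box\left(f(\rho)\varphi\right)=-\frac23(\rho f_\rho)_\rho\,\varphi$.
\end{description}
\end{lemma}

\begin{proof}
We have $d\omega_v=0$ and $\omega_v^3=4e^{2s}\alpha_1\wedge\alpha_2\wedge\eta$, so $\omega_v$ is K\"ahler and Ricci-flat on $Z^*$. Let $v>0$. Since $(c-v)\sqrt{c+2v}=|z|^2$, the function $c-v$ is a smooth function of $|z|^2$ with a simple zero at $0$. Thus $\omega_v=2v\alpha_1+\sq\,\p\bp F(|z|^2)$, with $F$ smooth and increasing to first order at $0$, is a metric on $Y^+$. The form $|z|^4\alpha_2$ is smooth on $Y^+$, and hence so is $\Phi_v$. The case $v<0$ is symmetric.

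For radial functions, $-\Box f=(c^2-v^2)^{-1}\p_c(\frac23\rho^3\p_cf)$, and $|\p c|^2=c'$. These formulas give the rest of (1). Part (2) follows from scaling and the equation for $c$. Part (3) follows from (\ref{Xi}), because $*\Phi_v=-\frac23\rho^3c^{-2}\varphi\wedge\eta$. Finally, $\varphi$ is the pull-back of a harmonic $2$-form on the five-dimensional link. Therefore $D^2(f\varphi)=-(f_{rr}+r^{-1}f_r)\varphi$, which is (4).
\end{proof}

\subsection{An approximate solution}

We write the flow (\ref{HCF}) as $\p_tG=\sF(G)$ for the bivector $G=h^{-1}$. If $g$ is a background metric with Chern connection $\nabla$, then
\begin{equation}\label{structure}
\sF(G)=G^{p\bar q}\nabla_p\nabla_{\bar q}G+\mathcal A(\nabla G,T_g)+\mathcal B(\Theta_g).
\end{equation}
Here $\mathcal A$ is a quadratic form and $\mathcal B$ is linear, with coefficients depending smoothly on $G$ and $g$. We use $g$ to identify bivectors with $(1,1)$-forms. If $g$ is K\"ahler and Ricci-flat, then $\sF(g^{-1})=0$ and $Q$ does not contribute to the linearization. The linearization is then
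\[
u\longmapsto g^{p\bar q}\nabla_p\nabla_{\bar q}u_{k\bar\ell}+\Theta_{i\bar jk\bar\ell}u^{i\bar j}=-(\Box u)_{k\bar\ell}
\]
by the Bochner formula.

Since $M_0$ has a node, we can identify neighborhoods of $\Gamma^\pm$ with $\{\rho\le4\}\subset Y^\pm$. We extend $\rho$ smoothly to the rest of $M$, with values greater than $4$. From now on $0<|t|<1$, we work on $M^-$ for $t<0$ and on $M^+$ for $t>0$, and
\[
v=t^3,\qquad \sigma=\rho+|t|^3,\qquad \ell=\rho+|t| .
\]
Note that $C^{-1}\ell^3\le\sigma\le\ell$. Fix a Hermitian metric $g_*$ on $M$ and put $g_t=\chi(\rho)\omega_v+(1-\chi(\rho))g_*$. All norms refer to $g_t$. We use only the following properties.
\begin{description}
\item[(a)] $g_t=\omega_v$ on $\{\rho\le1\}$.
\item[(b)] On $\{\rho\ge\frac12\}$, $g_t$ is continuous across $t=0$. There $g_t$, $g_t^{-1}$ and $t^{-2}\p_tg_t$ are bounded together with all spatial derivatives.
\end{description}

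The polynomial
\[
V(\rho,t)=t^3+\tfrac92t^2\rho+\tfrac{27}8t\rho^2+\tfrac9{16}\rho^3
\]
solves $V_t=\frac23(\rho V_\rho)_\rho$, and $V(0,t)=v$. Put $W=V(c,t)-v$. For a small $\rho_0>0$, to be fixed in Proposition \ref{energy}, define
\[
\bar u=-\chi(c/\rho_0)\,W\Phi_v,\qquad \bar G=g_t^{-1}+\bar u,\qquad \sE=\p_t\bar G-\sF(\bar G).
\]

\begin{lemma}\label{error}
We have $\bar u=O_*(\ell^2)$, uniformly in $\rho_0$. For fixed small $\rho_0$ and small $|t|$, we have $\sE=O_*(\ell^5\sigma^{-2})$.
\end{lemma}

\begin{proof}
Let $W_t$ be the time derivative at fixed $c$. Then $W=O_*(\sigma\ell^2)$ and $W_t=O_*(\sigma\ell)$, which gives the first claim. The second claim is clear where $\rho\geq\rho_0/2$. On $\{c\le\rho_0\}$ we use $\dot v=O(\ell^2)$, $\p_vc=O_*(1)$ and $\p_v\Phi_v=O_*(\sigma^{-2})$ to get
\[
-\sE=\dot v\,\p_v\omega_v+W_t\Phi_v+\Box(W\Phi_v)+O_*(\ell^4\sigma^{-1}).
\]
Each of the first three terms is $O_*(\ell^2\sigma^{-1})$. This is enough on $\{\rho\le|v|\}$, where $\sigma\le2\ell^3$. On $\{\rho\ge|v|\}$, replace $\omega_v,c,\Phi_v,\p_v\omega_v$ by $\omega_0,\rho,\varphi,\varphi$. By Lemma \ref{model}(2), the three terms change by $O_*(|v|\ell^2\sigma^{-2})$. By Lemma \ref{model}(4), their sum becomes $\left(V_t-\frac23(\rho V_\rho)_\rho\right)\varphi=0$.
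\end{proof}

\section{Bochner type estimates for the perturbation}

We look for solutions of the form $G=\bar G+u$. By (\ref{structure}), as long as $u$ and $\bar u$ are small,
\begin{equation}\label{ueq}
\p_tu=-\Box u+(\bar u+u)^{p\bar q}\nabla_p\nabla_{\bar q}u+\sR-\sE,
\end{equation}
where
\begin{equation}\label{remainder}
|\sR|\le C\left(|\nabla u|^2+\sigma^{-1}|u|^2\right)+C\left(b+\mathbf 1_{\{\rho\ge1\}}\right)\left(\sigma^{-1/2}|\nabla u|+\sigma^{-1}|u|\right)
\end{equation}
and $b=\sum_{j\le2}\sigma^{j/2}|\nabla^j\bar u|\le C\ell^2$. The constants here do not depend on $\rho_0$.

\subsection{Integral estimates}

\begin{lemma}\label{hardy}
There are $\eps\in(0,\frac1{10})$ and $C>0$ such that the following hold.
\begin{description}
\item[(1)] For every $v\in\R$ and every smooth compactly supported $2$-form $w$ on $Y_v$,
\[
\int\sigma^\eps\left(|\nabla w|^2+\sigma^{-1}|w|^2\right)\le C\int\sigma^\eps|Dw|^2 .
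\]
\item[(2)] Let $w$ be a real $(1,1)$-form on $Z^*$ with bounded support, such that $Dw\in L^2$ and $\rho^{(\eps-1)/2}w\in L^2$. Then $w$ is a limit, in the norm $\|w\|_{L^2}+\|Dw\|_{L^2}$, of smooth real $(1,1)$-forms with compact support in $Z^*$.
\end{description}
\end{lemma}

\begin{proof}
See the Appendix.
\end{proof}

Put $m=(\sigma/\ell)^\eps\le1$. For small $|t|$ and every $2$-form $w$ on $M^\pm$, we have
\begin{equation}\label{hardyM}
I(w):=\int m\left(|\nabla w|^2+\sigma^{-1}|w|^2\right)\le C_0\int\left(|Dw|^2+\ell^{-1}|w|^2\right).
\end{equation}
Indeed, apply Lemma \ref{hardy}(1) to $\chi(c/|t|)w$. On the support of the remaining part of $w$, the functions $\sigma$ and $\ell$ are comparable and the curvature is $O(\ell^{-1})$, so the Bochner formula applies.

We call a solution \emph{admissible} if $|u|\le\delta m$, where $\delta$ is the constant in the next proposition.

\begin{proposition}\label{energy}
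There are positive constants $\delta,\rho_0,\kappa,C$ with the following property. Let $u$ be an admissible solution with $|t|$ small, let $\psi(x,t)$ be Lipschitz, and put $w=e^{-\psi}u$. Then
\begin{align}\label{energyineq}
\frac d{dt}\int|w|^2+\kappa\int|Dw|^2+\kappa I(w)\le{}&\int\left(-2\psi_t+C|\nabla\psi|^2+\ell^{-1}+C\right)|w|^2\\
&+C\int e^{-2\psi}\ell^{10+\eps}\sigma^{-3-\eps}.\nonumber
\end{align}
\end{proposition}

\begin{proof}
We have $\ell^2\le C\ell^{2-2\eps}m$ and $|\p_tg_t|\le Ct^2\sigma^{-1}$. So, for a given $\delta$, we can choose $\rho_0$ and $|t|$ so small that $b\le\delta m$ and $|\p_tg_t|\le\delta m\sigma^{-1}$. Pair (\ref{ueq}) with $2e^{-2\psi}u$ and integrate. The main term is
\[
-2\int\langle\Box u,e^{-2\psi}u\rangle=-\int|Dw|^2+\int|d\psi|^2|w|^2 .
\]
Integrate the other second order term by parts once. This term, the term $\sR$, and the terms containing $\p_tg_t$ contribute at most
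\[
C_1\delta\, I(w)+C_\delta\int(|\nabla\psi|^2+1)|w|^2,
\]
where $C_1$ does not depend on $\delta$. By Lemma \ref{error},
\[
2|\sE||u|\le\delta m\sigma^{-1}|u|^2+C_\delta\,\ell^{10+\eps}\sigma^{-3-\eps}.
\]
Choose $\delta$ with $(C_1+1)\delta\le1/(4C_0)$, and apply (\ref{hardyM}).
\end{proof}

\subsection{Pointwise estimates}

Let $\Delta_G=G^{p\bar q}\nabla_p\nabla_{\bar q}$. We take $\delta$ smaller if necessary. By (\ref{ueq}) and (\ref{remainder}), an admissible solution satisfies
\begin{equation}\label{sub}
(\p_t-\Delta_G)|u|^2\le-\tfrac12|\nabla u|^2+C\sigma^{-1}|u|^2+C\ell^{10}\sigma^{-3}.
\end{equation}

\begin{lemma}\label{local}
Let $P$ be the backward parabolic cylinder with vertex $(x,t)$, radius $a\sqrt\sigma$ and length $a^2\sigma$, where $a>0$ is small and fixed. If $u$ is admissible on $P$, then at $(x,t)$
\[
|u|^2\le C\Big(\sigma^{-4}\iint_P|u|^2+\ell^{10}\sigma^{-2}\Big),\qquad
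\sigma^{j/2}|\nabla^ju|\le C_j\Big(\sup_P|u|+\ell^5\sigma^{-1}\Big).
\]
If $P$ is truncated at the initial time, the first estimate holds after adding the supremum of the initial $|u|^2$. The second holds after adding a scale invariant norm of finitely many initial derivatives.
\end{lemma}

\begin{proof}
Rescale so that $\sigma=1$ at the vertex. The first estimate is the local maximum principle for subsolutions of uniformly parabolic equations (\cite[Chapter VII]{Li}), applied to (\ref{sub}). In the truncated case, apply it to the positive part of $|u|^2$ minus its initial supremum, extended by zero.

The second estimate follows from Bernstein's method, as in \cite{Si}. Differentiating (\ref{ueq}) gives
\[
(\p_t-\Delta_G)|\nabla u|^2\le-\tfrac12|\nabla^2u|^2+C_1|\nabla u|^4+C,
\]
with $C_1$ independent of $\delta$. Take $\beta>0$ small and $\delta^2\ll\beta$. Then $f=(\beta+|u|^2)|\nabla u|^2$ satisfies $(\p_t-\Delta_G)f\le-C^{-1}f^2+C$. Hence $\nabla u$ is bounded on a smaller cylinder. Interior parabolic estimates then bound all higher derivatives. Now (\ref{ueq}) is a linear system for $u$ with controlled coefficients and source $-\sE$, and Schauder estimates finish the proof.
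\end{proof}

In particular, on a compact time interval not containing $0$, a solution can be continued as long as $|u|\le\frac\delta2m$. Since $\ell/\sigma\le C\ell^{-2}$, there is $A_0>0$ such that
\begin{equation}\label{A0}
A_0\,\ell^p(\ell/\sigma)^{3/2}\le\tfrac\delta2m\qquad\text{for all } p\in[3.4,4].
\end{equation}

\begin{proposition}\label{pointwise}
Let $3.4\le p<q<4$ and $A,B>0$. There is $t_*>0$ with the following property. Let $u$ be an admissible solution on $[t_0,t_1]\subset[-t_*,t_*]\setminus\{0\}$ such that
\[
|u(t_0)|\le\min\left(B\ell^q,\tfrac14A\ell^p\right),\qquad
\int e^{-\rho/|t|}|u(t)|^2\le B|t|^{2q+3}\quad\text{for all }t\in[t_0,t_1].
\]
Then $|u|\le A\ell^p(\ell/\sigma)^{3/2}$.
\end{proposition}

\begin{proof}
For $L\ge4$, consider on $\{\rho\ge2L|t|\}$ the barrier
\[
f=\tfrac12A^2\rho^{2p}\left(1+Lt/\rho\right).
\]
It lies between $\frac14A^2\rho^{2p}$ and $\frac34A^2\rho^{2p}$. We have $\p_tf=\frac12LA^2\rho^{2p-1}$, while $|\Delta_Gf|+\sigma^{-1}f\le CA^2\rho^{2p-1}$ with $C$ independent of $L$. The source in (\ref{sub}) is at most $C\rho^7\le C'\rho^{2p-1}$ in this region. So we can fix $L$ such that $f$ is a supersolution of (\ref{sub}) without the gradient term. At $t=t_0$ we have $|u|^2\le f$.

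On $\{\rho\le2L|t|\}$, apply Lemma \ref{local} with $a$ depending on $L$. It gives
\[
|u|\le C(L,B)\,\ell^q(\ell/\sigma)^{3/2}.
\]
Here $\ell\le(2L+1)t_*$ and $q>p$. For small $t_*$, this proves the claim in this region, and also gives $|u|^2\le f$ on $\{\rho=2L|t|\}$. The maximum principle gives $|u|^2\le f$ in the outer region.
\end{proof}

\section{Singularities and flops of Hermitian curvature flows}

\subsection{The flow before the singular time}

For $t<0$ we take $\psi=\rho/(K|t|)$, with $K\ge2$ large and fixed. Then $\psi_t=\rho/(Kt^2)$, and $C|\nabla\psi|^2\le\psi_t+C|t|$ by Lemma \ref{model}(1). The volume of $\{\rho\le x\}$ is a constant multiple of $x^3$ for $x\le1$. Hence (\ref{energyineq}) gives, for $E(t)=\int|w|^2$,
\begin{equation}\label{back}
\frac{dE}{dt}+\kappa\int|Dw|^2+\kappa I(w)+\int\frac{\rho}{Kt^2}|w|^2\le\frac2{|t|}E+C|t|^{10-2\eps}.
\end{equation}

The limit of the rescaled equation is the heat equation on the cone. Let $C_c^\infty$ be the space of smooth real $(1,1)$-forms with compact support in $Z^*$. Let $H$ and $\sV$ be its completions in the norms
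\[
\|x\|^2=\int e^{-2\rho/K}|x|^2\qquad\text{and}\qquad\int\left(|Dx|^2+(1+\rho)|x|^2\right).
\]
Fix $\theta=1/20$. An \emph{energy solution} is a solution of $\p_tu=-\Box u$ on $Z^*\times[-1,-\theta]$ with $e^{-\psi}u\in L^2([-1,-\theta];\sV)$. For $K$ large, the equation for $e^{-\psi}u$ is given by a bounded form on $\sV$ which is coercive up to a multiple of the $L^2$ norm. By Lions' theorem (\cite[Chapter 3]{LM}), each $x\in H$ is the initial value of a unique energy solution, and $e^{-\psi}u$ is continuous in time with values in $L^2$.

Let $S_\tau$ be the pull-back by the dilation $\rho\mapsto\tau\rho$, multiplied by the constant which makes it preserve pointwise $\omega_0$-norms. We obtain a bounded operator
\[
U:H\to H,\qquad Ux=S_\theta\,u(-\theta).
\]

Let $N\in(3.7,3.8)$. For small $\tau_0>0$ and $x_0\in C_c^\infty$, we solve (\ref{ueq}) on $M^-$ with
\begin{equation}\label{initial}
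u(-\tau_0)=\tau_0^NS_{\tau_0}^{-1}x_0 .
\end{equation}
Here $x_0$ is regarded as a bivector by means of $\omega_0$. Put $\tau_i=\theta^i\tau_0$ and
\[
e_i^2=\tau_i^{-2N-3}E(-\tau_i),\qquad
x_i=\tau_i^{-N}S_{\tau_i}\left(\mathbf 1_{\{\tau_i^2\le\rho\le1\}}\,u(-\tau_i)\right)\in H .
\]
On the indicated set $g_{-\tau_i}=\omega_0+O(\tau_i)$, so $\|x_i\|\le2e_i$.

\begin{lemma}\label{step}
The operator $U$ is compact. Moreover, let $x_0$ range over a bounded subset of a finite dimensional subspace of $C_c^\infty$, and let $B,\gamma>0$ and $0<A\le A_0$. The following holds for all sufficiently small $\tau_0$ and all $i\ge0$. Suppose that the solution exists and is admissible up to $-\tau_i$, and that $e_0,\dots,e_i\le B$. Then it exists and is admissible up to $-\tau_{i+1}$, and
\begin{gather}
|u|\le A\,\ell^{3.6}(\ell/\sigma)^{3/2}\quad\text{on }[-\tau_0,-\tau_{i+1}],\label{ubound}\\
\|x_{i+1}-\theta^{-N}Ux_i\|\le\gamma,\qquad e_{i+1}\le\|x_{i+1}\|+\gamma .\label{onestep}
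\end{gather}
\end{lemma}

\begin{proof}
Note that $2N+3<11-2\eps$. Integrate (\ref{back}) over each interval $[-\tau_j,-\tau_{j+1}]$ with $j\le i$. As long as the solution is admissible, this gives $E(t)\le C(B)|t|^{2N+3}$. Proposition \ref{pointwise}, with $p=3.6$ and $q=N$, gives (\ref{ubound}). By (\ref{A0}), the solution then continues up to $-\tau_{i+1}$.

To prove (\ref{onestep}), consider any sequence of such solutions and indices $i$, with $\tau_0\to0$. It suffices to show that both errors tend to zero along a subsequence. We may assume that $x_i$ converges weakly to some $x\in H$. Rescale by
\[
\tilde u(t)=\tau_i^{-N}S_{\tau_i}u(\tau_it),\qquad t\in[-1,-\theta],
\]
and let $\tilde w$ and $\tilde E$ be the corresponding weighted form and energy. The rescaled background is $\omega_v$ with $v=\tau_i^2t^3\to0$. By (\ref{back}),
\begin{gather}
\sup_t\tilde E+\iint\left(|D\tilde w|^2+\rho|\tilde w|^2\right)+\int I(\tilde w)\,dt\le C,\label{bounds}\\
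\tilde E(-\theta)\le e^{C(-\theta-t)}\tilde E(t)+o(1).\label{mono}
\end{gather}
By Lemma \ref{local}, a subsequence of $\tilde u$ converges on compact subsets of $Z^*\times(-1,-\theta]$, with all spatial derivatives, to some $u_\infty$.

Test the rescaled equation (\ref{ueq}) against a smooth form with compact support in $Z^*\times[-1,-\theta]$. After one integration by parts, the terms quadratic in $u$ are $O(\tau_i^N)$, by (\ref{bounds}). The terms involving $\bar u$ or $\p_tg_t$ are $O(\tau_i^2)$, and the source is $O(\tau_i^{4-N})$. Hence $u_\infty$ solves $\p_tu_\infty=-\Box u_\infty$ with initial value $x$. The bounds (\ref{bounds}) pass to the limit. By Lemma \ref{hardy}(2) and a cutoff at infinity, $u_\infty$ is the energy solution.

It remains to show that no mass is lost at the final time. By (\ref{bounds}), the space-time integral of $|\tilde w|^2$ over $\{\rho\le a\}$ is at most $C(a+o(1))^{1-\eps}$, and over $\{\rho\ge R\}$ it is at most $C/R$. So, along a subsequence, $\tilde E(t)$ converges to the energy $E_\infty(t)$ of $u_\infty$ for almost every $t$. Let such $t$ tend to $-\theta$ in (\ref{mono}). Since $E_\infty$ is continuous, $\limsup\tilde E(-\theta)\le E_\infty(-\theta)$. Together with local convergence, this gives
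\[
x_{i+1}\to\theta^{-N}Ux\ \text{ in }H,\qquad e_{i+1}\to\|\theta^{-N}Ux\| .
\]

Energy solutions with bounded initial values also satisfy (\ref{bounds}) and (\ref{mono}), by Lemma \ref{hardy}(1) with $v=0$. So the same argument shows that $U$ maps weakly convergent sequences to convergent ones. Thus $U$ is compact and $Ux_i\to Ux$. This proves (\ref{onestep}).
\end{proof}

\begin{proposition}\label{before}
Let $0<A\le A_0$. For all sufficiently small $\tau_0$, there is a solution on $M^-\times[-\tau_0,0)$ with $|u|\le A\ell^{3.6}(\ell/\sigma)^{3/2}$.
\end{proposition}

\begin{proof}
Since $U$ is compact, we can choose $N\in(3.7,3.8)$ so that $\Lambda=\theta^{-N}U$ has no spectrum on the unit circle. Then $H=H^+\oplus H^-$, where both summands are invariant and $H^+$ is finite dimensional. There are equivalent norms $|\cdot|$ and a number $\beta>0$ such that
\[
|\Lambda y|\ge(1+2\beta)|y|\ \text{ on }H^+,\qquad |\Lambda y|\le(1-2\beta)|y|\ \text{ on }H^- .
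\]
Let $P^\pm$ be the projections. By density, there is a linear map $J:H^+\to C_c^\infty$ with $P^+Jy=y$ and $|P^-Jy|\le|y|$. For $y$ in the closed unit ball of $H^+$, take $x_0=Jy$ in (\ref{initial}), and put $y_i=P^+x_i$.

Choose $B$ so that $|P^\pm x|\le1$ implies $\|x\|\le B-1$. Apply Lemma \ref{step} with $\gamma<1$ so small that $\|x\|\le\gamma$ implies $|P^\pm x|\le\beta$. Suppose that $|y_j|\le1$ for all $j\le i$. By induction, $|P^-x_j|\le1$ and $e_j\le B$ for all $j\le i$. Therefore $y_{i+1}$ is defined, and
\begin{equation}\label{cone}
|y_{i+1}-\Lambda y_i|\le\beta .
\end{equation}
It depends continuously on $y$, since solutions depend continuously on their initial data.

Let $\sK_i$ be the compact set of $y$ with $|y_j|\le1$ for all $j\le i$. Let $\sW_i$ be the open set defined by the strict inequalities. If $|y_j|=1$, then $|y_{j+1}|>1$ by (\ref{cone}). Hence $|y_i|=1$ on $\p\sW_i$. By (\ref{cone}), the linear homotopy from $y_{i+1}$ to $\Lambda y_i$ has no zero on $\p\sW_i$. Excision and homotopy invariance of the degree give
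\[
\deg(y_{i+1},\sW_{i+1},0)=\deg(y_{i+1},\sW_i,0)=\pm\deg(y_i,\sW_i,0).
\]
Since $y_0=y$, all these degrees are $\pm1$. So the decreasing compact sets $\sK_i$ are nonempty. Any point of their intersection gives the required solution. (If $H^+=0$, take $x_0=0$.)
\end{proof}

By Lemma \ref{local}, this solution extends smoothly to $t=0$ on $M\setminus\Gamma^-$. The limit $u_0$ satisfies
\begin{equation}\label{u0}
|u_0|\le A\rho^{3.6},\qquad u_0=O_*(\rho^{3.6}).
\end{equation}

\subsection{The flow after the singular time}

\begin{proposition}\label{after}
If $A$ in (\ref{u0}) is small enough, there is a solution on $M^+\times(0,t_*]$, for some $t_*>0$, with $|u|\le A_0\ell^{3.4}(\ell/\sigma)^{3/2}$. It converges smoothly to $u_0$ on compact subsets of $M^+\setminus\Gamma^+$ as $t\to0$.
\end{proposition}

\begin{proof}
For small $t_0>0$, solve (\ref{ueq}) on $M^+$ with $u(t_0)=(1-\chi(\rho/t_0))u_0$. If $A$ is small, then $|u(t_0)|\le\frac14A_0\ell^{3.4}$. Also $|u(t_0)|\le C\ell^{3.5}$.

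In (\ref{energyineq}), take $\psi=5\log(\rho+Kt)$ with $K$ large. We have
\[
-2\psi_t=-\frac{10K}{\rho+Kt},\qquad \ell^{-1}\le\frac K{\rho+Kt},\qquad |\nabla\psi|^2\le\frac C{\rho+Kt}.
\]
So, as long as the solution is admissible, $E=\int(\rho+Kt)^{-10}|u|^2$ satisfies
\[
\frac{dE}{dt}\le CE+C\int\ell^\eps\sigma^{-3-\eps}\le CE+Ct^{-2\eps}.
\]
Moreover $E(t_0)\le C\int_0^C\rho^{7.2-10}\rho^2\,d\rho<\infty$. Thus $E$ is bounded independently of $t_0$, and therefore $\int e^{-\rho/t}|u|^2\le Ct^{10}$.

Apply Proposition \ref{pointwise} with $p=3.4$ and $q=3.5$. By (\ref{A0}), the solution exists and satisfies the stated bound up to a time $t_*$ independent of $t_0$. By Lemma \ref{local}, we can pass to a limit along a sequence $t_0\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $h(t)=(\bar G+u)^{-1}$, with $u$ given by Propositions \ref{before} and \ref{after}. We have $\ell^{3.4}(\ell/\sigma)^{3/2}\le C\ell^{2/5}$. By Lemma \ref{local}, for small $|t|$,
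\begin{equation}\label{final}
h(t)=g_t+O_*(\ell^{2/5}).
\end{equation}
On $\{\rho\le R|t|^3\}$, the metric $|t|^{-3}g_t$ is isometric to $\omega_{\pm1}$ on $\{\rho\le R\}$. This proves (3) and the statement about the area. The curvature of $h(t)$ is $O(\sigma^{-1})$ by (\ref{final}), and $\omega_{\pm1}$ is not flat. This completes the proof of (1).

Away from the curves, all spatial derivatives of $h$ are continuous across $t=0$. By the equation, $h$ is smooth there. At $t=0$, (\ref{final}) gives the asymptotics at the node. Finally, the set $\{\rho\le a\}$ has diameter at most $C\sqrt{a+|t|^3}$, and $h(t)\to h(0)$ uniformly outside it. This gives the Gromov-Hausdorff convergence.
\end{proof}

\section{The anomaly flow on balanced Hermitian manifolds}

Let $M$ be as in Theorem \ref{C}, and put $\nu=\sq\,\Omega\wedge\bar\Omega$. Contraction with $\nu$ identifies bivectors with $(2,2)$-forms. It takes $G=h^{-1}$ to $\frac12|\Omega|_h^2\,\omega_h^2$, where $|\Omega|_h^2=6\nu/\omega_h^3$. We call a bivector \emph{closed} if its $(2,2)$-form is closed. The next lemma is due to Fei-Phong (\cite{FP}); we recall the short proof.

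\begin{lemma}\label{FPlemma}
There is a choice of $Q$ for which (\ref{HCF}) preserves the closedness of $G$. If $G$ is a closed solution, then $\omega=|\Omega|_h^2\,\omega_h$ solves (\ref{anomaly}).
\end{lemma}

\begin{proof}
Take the flow of \cite{Us}, which in holomorphic coordinates reads
\[
\p_tG^{i\bar j}=G^{p\bar q}\p_p\p_{\bar q}G^{i\bar j}-\p_pG^{i\bar q}\,\p_{\bar q}G^{p\bar j}.
\]
Use coordinates in which $\Omega$ is constant. Then $G$ is closed if and only if $X^{\bar j}=\p_iG^{i\bar j}$ vanishes. Differentiating the equation gives
\[
\p_tX^{\bar j}=G^{p\bar q}\p_p\p_{\bar q}X^{\bar j}-\p_pX^{\bar q}\,\p_{\bar q}G^{p\bar j},
\]
so $X=0$ is preserved. When $X=0$, the flow is $\p_tG^{i\bar j}=\p_p\p_{\bar q}(G^{p\bar q}G^{i\bar j}-G^{i\bar q}G^{p\bar j})$. Contracting with $\nu$ gives $\p_t(\frac12|\Omega|_h^2\omega_h^2)=\sq\,\p\bp\omega$. Finally, $|\Omega|_\omega\omega^2=|\Omega|_h^2\omega_h^2$.
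\end{proof}

It therefore suffices to carry out the construction of Section 4 with closed bivectors.

\subsection{Cutting off closed forms}

\begin{lemma}\label{ddbar}
\begin{description}
\item[(1)] Every closed real $(2,2)$-current on $\{\rho<4\}\subset Y^\pm$ is $\sq\,\p\bp$-exact. The same holds for smooth forms.
\item[(2)] There are $j$ and $C$ with the following property. Let $\Psi$ be a smooth closed real $(2,2)$-form on $\{0<\rho<4\}$ which is $L^2$ for $\omega_0$. Then $\Psi=\sq\,\p\bp\gamma$ on $\{1\le\rho\le2\}$, with $\gamma$ smooth and
\[
\|\gamma\|_{C^2}\le C\left(\|\Psi\|_{L^2}+\|\Psi\|_{C^j(\{1/2\le\rho\le3\})}\right).
\]
In the same way, $\gamma$ can be bounded in any fixed $C^k$ norm.
\end{description}
\end{lemma}

\begin{proof}
(1) The domain retracts onto $\PP^1$ and is the union of two Stein open sets. So its fourth de Rham group vanishes, and so do its Dolbeault groups $H^{p,q}$ for $q\ge2$. Write the current as $d\beta$ with $\beta$ real. Since $H^{0,3}=0$, we can remove the components of type $(0,3)$ and $(3,0)$ from $\beta$. Then $\beta^{1,2}$ is $\bp$-closed, hence $\bp$-exact, and the claim follows.

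(2) Smooth $1$-forms on $Y^+$ have $\omega_0$-norm $O(\rho^{-1/2})$. Hence $\Psi$ extends as a current on $\{\rho<4\}\subset Y^+$. The extension is closed, because $|d\chi(\rho/a)|\,\rho^{-1/2}$ tends to $0$ in $L^2$ as $a\to0$. By (1), it is $\sq\,\p\bp$-exact. Bott-Chern cohomology can be computed with either currents or smooth forms (\cite{De}). So $\Psi$ has a smooth potential on the shell $\{\frac12<\rho<3\}$.

This argument uses smoothness only on that shell. Thus the projection $(\Psi,\gamma)\mapsto\Psi$ maps the Fr\'echet space of such pairs onto the Fr\'echet space of closed $L^2$ forms which are smooth on the shell. The open mapping theorem gives the estimate.
\end{proof}

After a dilation, (2) applies at every scale $a$. Replacing $\Psi$ by $\sq\,\p\bp(\chi(\rho/a)\gamma)$ on $\{a\le\rho\le2a\}$, we can cut $\Psi$ off on either side of this shell and keep it closed.

\begin{lemma}\label{background}
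One can arrange that $\nu=\omega_0^3/6$ on $\{\rho\le4\}$, that $g_t$ satisfies (a) and (b), and that $\bar G$ is closed.
\end{lemma}

\begin{proof}
Near $\Gamma^-$, write $\Omega=f\Omega_0$. Here $\Omega_0$ is the residue form of $Z$, which is homogeneous of degree $2$, and $f$ is a holomorphic unit on $Z$. Define $\lambda(z)^2=2\int_0^1f(xz)\,x\,dx$. The local automorphism $z\mapsto\lambda(z)z$ pulls $\Omega_0$ back to $\Omega$. So we may assume that $\Omega=\Omega_0$ near $\Gamma^-$.

Next we follow the gluing of Fu-Li-Yau (\cite{FLY}). Let $\Psi$ be a closed positive $(2,2)$-form on $M$. Near $\Gamma^-$, write $\Psi=\sq\,\p\bp\gamma$. Subtracting the pull-back of the closed form $\gamma|_{\Gamma^-}$, we may assume that $\gamma|_{\Gamma^-}=0$. Then $\gamma$ and its derivatives are $O(|z|)$ for the cylindrical metric $\alpha_1+\alpha_2+\eta$. Cutting off $\gamma$ gives a closed form which vanishes for $|z|\le a$, equals $\Psi$ for $|z|\ge2a$, and is $O(a)$ in between.

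Add to this the form $\Xi(f,0)$, with the following choice of $f$. It equals $Ca(|z|/a)^{8/3}$ for $|z|\le2a$. It then increases to a constant of size $O(a)$, and it is cut off in a fixed shell. The form $\Xi(f,0)$ is semipositive wherever $f$ and $f'$ are nonnegative. For $C$ large and then $a$ small, the sum is a closed positive form $\Psi_0$ on $M\setminus\Gamma^-$. Near $\Gamma^-$ it is a multiple of $\Xi(\rho^2,0)=\omega_0^2/2$. After dilating $z$ and multiplying $\Omega$ and $\Psi_0$ by constants, we have $\Psi_0=\omega_0^2/2$ and $\nu=\omega_0^3/6$ on $\{\rho\le4\}$.

Since $\omega_v^2/2=\Xi(c^2-v^2,vc')$, we define $g_t^{-1}$ to be the bivector corresponding to
\[
\Psi_0+\Xi\left(\chi(\rho)(c^2-v^2-\rho^2),\ \chi(\rho)\,vc'\right).
\]
It is closed, and it satisfies (a) and (b) for small $|t|$. On $\{\rho\le1\}$, contraction with $\nu$ is the Hodge star. So $\bar u$ is closed by Lemma \ref{model}(3).
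\end{proof}

\subsection{Flops of the anomaly flow}

Let $H_0\subset H$ be the closure of the space of closed elements of $C_c^\infty$.

\begin{lemma}\label{dense}
If $y\in U(H)$ is closed, then $y\in H_0$.
\end{lemma}

\begin{proof}
Write $y=S_\theta u(-\theta)$, where $u$ is an energy solution. First cut $y$ off near the vertex, at the scale $a$. By Lemma \ref{ddbar} and interior estimates for the heat equation, the change has norm at most
\[
C\sup_t\|u(t)\|_{L^2(\{\rho\le5\theta a\})}.
\]
This tends to zero as $a\to0$, since $e^{-\psi}u$ is continuous in $L^2$.

For $K$ large, Lions' theorem also applies with the weight $(2+t)\rho/K\le\psi$, which has the same initial value as $\psi$. By uniqueness, $e^{-2\rho/K}u(t)$ is bounded in $L^2$. Since $\theta=1/20$,
\[
\sup_t\|u(t)\|_{L^2(\{\rho\le5\theta R\})}\le Ce^{R/(2K)} .
\]
Now cut $y$ off near infinity, at the scale $R$. By Lemma \ref{ddbar} and interior estimates, the change has norm at most $\|\mathbf 1_{\{\rho\ge R\}}y\|+CR^ke^{-R/(2K)}$ for some fixed $k$. This tends to zero as $R\to\infty$.
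\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Use $Q$ from Lemma \ref{FPlemma} and $g_t$ from Lemma \ref{background}. If $x_0$ in (\ref{initial}) is closed, then $u(t)$ stays closed. So each limit $\theta^{-N}Ux$ of the elements $x_{i+1}$ in the proof of Lemma \ref{step} is closed. By Lemma \ref{dense}, it lies in $H_0$. This has two consequences.
\begin{description}
\item[(1)] For closed initial data, we may add $\operatorname{dist}(x_{i+1},H_0)\le\gamma$ to the conclusions (\ref{onestep}).
\item[(2)] Taking $i=0$ and a fixed closed $x_0\in C_c^\infty$, we get $U(H_0)\subset H_0$.
\end{description}
Let $\Pi$ be the orthogonal projection onto $H_0$. Then $\Pi x_i$ satisfies (\ref{onestep}), with $\gamma$ replaced by a fixed multiple of $\gamma$. Repeat the proof of Proposition \ref{before} with $H_0$, $U|_{H_0}$ and $\Pi x_i$ in place of $H$, $U$ and $x_i$. The map $J$ can now be chosen with closed values. We obtain a closed solution for $t<0$.

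Its limit $u_0$ is closed. In Proposition \ref{after}, cut off $u_0$ at the scale $t_0$ by Lemma \ref{ddbar} instead. On the shell, the result and its scaled derivatives are $O(t_0^{3.6})$. So it obeys the same initial bounds when $t_0$ is small, and we obtain a closed solution for $t>0$.

By Lemma \ref{FPlemma}, $\omega=|\Omega|_h^2\omega_h$ solves (\ref{anomaly}). By (\ref{final}), $|\Omega|_h^2=1+O_*(\ell^{2/5})$ near the curves. Hence $\omega$ also satisfies (\ref{final}) there, and (1), (2), (3) follow as before.
\end{proof}

\section{Examples of singularities on Calabi-Yau manifolds}

\begin{example}[Quintic threefolds]\label{quintic}
A general quintic $M\subset\PP^4$ contains lines with normal bundle $\sO(-1)^{\oplus2}$ (\cite{Ka}). Theorems \ref{A} and \ref{C} apply to each of them. Since $b_2(M)=1$, no K\"ahler class degenerates on a single line. Nevertheless, the flow contracts exactly one line.

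The flop $M^+$ also has $b_2=1$. The transform of the hyperplane class has degree $-1$ on $\Gamma^+$, and it has positive degree on the curves disjoint from $\Gamma^+$. So $M^+$ is not K\"ahler.

The conserved class of the anomaly flow on $M$ is the square of a K\"ahler class, because $b_4(M)=1$. By Yau's theorem, it contains a stationary solution. Thus the singularity of Theorem \ref{C} occurs in a class where the flow has a fixed point.
\end{example}

\begin{proof}[Proof of Corollary \ref{B}]
For (\ref{HCF}) and $n=3$, see Example \ref{quintic}. For $n>3$, take the product with a flat abelian variety. The torsion and curvature of the product come from the first factor, so the product metric solves (\ref{HCF}).

For (\ref{second}) with $\mu\ne0$, take the solution with $Q=0$, and choose $\tau$ with $\mu\tau<1$. Since $\Theta^{(2)}$ is invariant under constant rescaling, $e^{\mu t}h\left(-\tau+(1-e^{-\mu t})/\mu\right)$ solves (\ref{second}). It becomes singular in finite time.
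\end{proof}

\section{Appendix: The proof of the weighted estimates}

We prove Lemma \ref{hardy}, by the usual method for elliptic operators on conical manifolds. Trivialize the bundle of forms on $Z^*$ by radial parallel transport. Then $D=J(\p_r+r^{-1}A_1)$, where $J$ is unitary and $A_1$ is a self-adjoint elliptic operator on the link (\cite{BS}). Put $x=\log r$, $y=r^2w$ and $A=A_1-2$. For any real $a$,
\begin{equation}\label{cyl}
\int r^{2a}|Dw|^2=\int e^{2ax}\|(\p_x+A)y\|^2dx,\qquad
\int r^{2a-2}|w|^2=\int e^{2ax}\|y\|^2dx .
\end{equation}
The spectrum of $A$ is discrete. Fix $\eps\in(0,\frac1{10})$ smaller than the modulus of every nonzero eigenvalue.

\begin{lemma}\label{liouville}
Let $w$ be a $2$-form on $(Y^\pm,\omega_{\pm1})$ with $Dw=0$ and $\int\sigma^{\eps-1}|w|^2<\infty$. Then $w=0$.
\end{lemma}

\begin{proof}
By interior estimates, $w=O_*(r^{-2-\eps})$ on the end. Integrating along rays from infinity gives a primitive of $w$ on the end, of size $O_*(r^{-1-\eps})$. By Poincar\'e duality, $H^2_c(Y^\pm)\cong H_4(\PP^1)=0$. Hence $w=d\beta$ on all of $Y^\pm$, with $\beta=O_*(r^{-1-\eps})$.

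By Lemma \ref{model}(1), $\Box c^{-\eps/2}\ge C^{-1}c^{-1-\eps/2}$. Using this barrier and an exhaustion, solve $d^*df=d^*\beta$ with $f=O_*(c^{-\eps/2})$. The $1$-form $\beta-df$ is coclosed, and $d^*d(\beta-df)=d^*w=0$. So it is harmonic, and it tends to zero at infinity. Since the metric is Ricci-flat, the Bochner formula shows that its squared norm is subharmonic. Therefore $\beta=df$ and $w=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{hardy}]
(1) Let $v=0$, and put $\hat y=e^{\eps x}y$. Since $A$ is self-adjoint and $\eps$ is not an eigenvalue,
\[
\int\|(\p_x+A-\eps)\hat y\|^2dx=\int\left(\|\p_x\hat y\|^2+\|(A-\eps)\hat y\|^2\right)dx\ge C^{-1}\int\|\hat y\|^2dx .
\]
By (\ref{cyl}), this bounds the term of order zero. The Bochner formula then bounds the gradient term.

For $v\ne0$, we may assume $v=\pm1$ by scaling. By Lemma \ref{model}(2), the inequality on the cone persists for forms supported far out on the end. A partition of unity gives
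\[
\int\sigma^\eps\left(|\nabla w|^2+\sigma^{-1}|w|^2\right)\le C\int\sigma^\eps|Dw|^2+C\int_{\{\rho\le R\}}|w|^2
\]
for some $R$. Suppose that (1) fails. Take a sequence for which the left side equals $1$ and $\int\sigma^\eps|Dw|^2\to0$. By Rellich's theorem, a subsequence converges locally in $L^2$ to a nonzero form as in Lemma \ref{liouville}. This is a contradiction.

(2) By (\ref{cyl}), $f=(\p_x+A)y$ and $e^{\eps x}y$ are square integrable, and $y=0$ for large $x$. Expand in eigenvectors of $A$. For an eigenvalue $\lambda\ne0$, the equation $(\p_x+\lambda)y_\lambda=f_\lambda$ has a solution in $L^2(\R)$ of norm at most $\|f_\lambda\|/|\lambda|$. It differs from $y_\lambda$ by a multiple of $e^{-\lambda x}$. This multiple vanishes: for $\lambda>\eps$ by the condition at $-\infty$, and for $\lambda<0$ by the condition at $+\infty$. For $\lambda=0$, the one-dimensional Hardy inequality gives $y_0/x\in L^2(-\infty,-1)$. Hence $y/x$ is square integrable near $-\infty$.

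It follows that $\chi(-x/R)\,w\to w$ in the required norm as $R\to\infty$. These forms have compact support in $Z^*$, and mollification finishes the proof.
\end{proof}

\end{document}
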